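\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\BB{{\mathbb B}}
\def\cX{{\cal X}} \def\cU{{\cal U}} \def\cV{{\cal V}}
\def\cG{{\cal G}} \def\cO{{\cal O}} \def\cC{{\cal C}}
\def\eps{\varepsilon}
\def\Int{\operatorname{Int}}

\begin{document}

\title{Robust transitivity and mixing of singular hyperbolic attractors in the $C^r$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Crovisier and Yang proved that, for an open and dense set of $C^1$ vector fields, the singular hyperbolic Lyapunov stable chain-recurrence classes are robustly transitive attractors. Their proof depends on perturbation lemmas that are known only in the $C^1$ topology.

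We prove this result in the $C^r$ topology for every $1\le r\le\infty$, in any dimension, and show that the attractors containing a singularity are $C^1$-robustly topologically mixing. We also show that Lyapunov stability cannot be omitted in dimension four or more.
\end{abstract}

\section{Introduction}

The geometric Lorenz attractors \cite{GW} remain transitive after perturbation, although they contain a singularity and are not structurally stable. Morales, Pacifico and Pujals \cite{MPP} identified the structure behind these examples, called singular hyperbolicity. Crovisier and Yang \cite{CY}, building on \cite{PYY}, showed that this structure typically forces robust transitivity. For a $C^1$-open and $C^1$-dense set of vector fields, every singular hyperbolic Lyapunov stable chain-recurrence class is a robustly transitive attractor.

The density in their theorem comes from the connecting lemma for pseudo-orbits \cite{BC}, whose perturbations are only $C^1$-small. The theorem therefore does not exclude a $C^2$-open set of exceptions. The paper \cite{CY} also asks whether Lyapunov stability can be dropped (Question~1) and whether the attractors are robustly mixing (Question~2). We address these three problems.

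\paragraph{Precise setting.}
Let $M$ be a closed Riemannian manifold and $\cX^r(M)$, $1\le r\le\infty$, its space of $C^r$ vector fields. We write $\varphi^X_t$ or $\varphi_t$ for the flow of $X$. The zeros of $X$ are its \emph{singularities}, and the other points are \emph{regular}.

We write $x\dashv y$ if for every $\eps>0$ there are points $x=x_0,\dots,x_n=y$, $n\ge1$, and times $t_i\ge1$ with $d(\varphi_{t_i}(x_i),x_{i+1})<\eps$. When $x\dashv x$, the \emph{chain-recurrence class} of $x$ is $C(x)=\{y: x\dashv y\dashv x\}$. A compact invariant set $\Lambda$ is:
\begin{itemize}
\item \emph{Lyapunov stable} if it has arbitrarily small forward invariant neighborhoods;
\item \emph{transitive} if one of its forward orbits is dense in it;
\item \emph{topologically mixing} if any non-empty open subsets $A,A'$ of $\Lambda$ satisfy $\varphi_t(A)\cap A'\ne\emptyset$ for all large $t$;
\item \emph{attracting} if it is Lyapunov stable and attracts one of its neighborhoods, and an \emph{attractor} if it is also transitive;
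\item \emph{robustly transitive} if it is the maximal invariant set of a compact neighborhood whose maximal invariant set is transitive for every $Y$ that is $C^1$-close to $X$.
\end{itemize}
The set $\Lambda$ is \emph{singular hyperbolic} if, for $X$ or for $-X$, it has a dominated splitting $E^{ss}\oplus E^{cu}$ into non-zero bundles such that $E^{ss}$ is uniformly contracted and the area of every $2$-plane of $E^{cu}$ is uniformly expanded.

The \emph{homoclinic class} of a hyperbolic periodic orbit is the closure of its transverse homoclinic points. It is a transitive set. Two such orbits are \emph{homoclinically related} if the unstable manifold of each has a transverse intersection with the stable manifold of the other.

\paragraph{Statement of the results.}
In the first two theorems density refers to the $C^r$ topology, whereas robustness refers to all $C^1$ perturbations.

\begin{MainTheorem}\label{A}
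For every $1\le r\le\infty$ there is a $C^r$-open and $C^r$-dense set $\cU^r\subset\cX^r(M)$ whose elements have the following property: each singular hyperbolic Lyapunov stable chain-recurrence class is a robustly transitive attractor.
\end{MainTheorem}

A class without singularities is uniformly hyperbolic. For the other classes we prove more.

\begin{MainTheorem}\label{B}
The set $\cU^r$ can be chosen so that the following holds. Let $\Lambda$ be a class of $X\in\cU^r$ as in Theorem~\ref{A}, which contains a singularity and is not reduced to it. There are a neighborhood $U$ of $\Lambda$ and a $C^1$-neighborhood $\cV$ of $X$ such that, for every $Y\in\cV$, the maximal invariant set $\Lambda_Y$ of $\overline U$ is an attractor, $\Lambda_X=\Lambda$, and:
\begin{enumerate}
\item $\Lambda_Y$ is a homoclinic class, all its periodic orbits are homoclinically related, and their stable manifolds are dense in $U$;
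\item $\Lambda_Y$ is topologically mixing.
\end{enumerate}
\end{MainTheorem}

For $r=1$, Theorem~\ref{A} and item~1 are due to \cite{CY}. Item~2 is new also for $r=1$. It answers \cite[Question 2]{CY} for attractors with singularities. The non-singular case is treated by Field, Melbourne and T\"or\"ok \cite{FMT}.

The answer to \cite[Question 1]{CY} is negative.

\begin{MainTheorem}\label{C}
If $\dim M\ge4$, there is a non-empty open set $\cO\subset\cX^1(M)$ such that every $Y\in\cO$ has a singular hyperbolic chain-recurrence class $C(\sigma_Y)$ which contains periodic orbits and is not robustly transitive. For every $1\le r\le\infty$, the fields for which this class is not transitive are $C^r$-dense in $\cO\cap\cX^r(M)$.
\end{MainTheorem}

The bound on the dimension is optimal by \cite[Corollary C]{CY}.

\paragraph{Further discussions.}
The earlier results in higher regularity closest to Theorem~\ref{A} are three-dimensional. Morales and Pacifico \cite{MP} proved $C^r$-robust transitivity for singular hyperbolic attractors with one singularity, assuming that closed orbits are robustly dense. Shi, Tian and Wang \cite{STW} proved a $C^r$ connecting lemma for the unstable manifold of the singularity of a geometric Lorenz attractor. They use a $C^1$ stable foliation and a one-dimensional quotient map. Our perturbation also moves the unstable manifold of a singularity, but neither of these tools is available here.

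Mixing was known for generic homoclinic classes \cite{AAB}, and on a $C^2$-open and dense set when $\dim E^{cu}=2$ \cite{AM}. Li and Liu \cite{LL} recently obtained rapid mixing of equilibrium states on a $C^2$-open and $C^1$-dense set of star flows with a pressure gap. Theorem~\ref{B} gives no rate, but its conclusion is $C^1$-open and $C^r$-dense.

Classes that densely fail to be transitive were constructed for diffeomorphisms by Bonatti, Crovisier, Gourmelon and Potrie \cite{BCGP}, whose idea of isolating orbits inside a class we borrow. For multi-singular hyperbolic flows, see da Luz \cite{dL}. The preprint \cite{RV} of Rego and Vivas states that a non-trivial singular hyperbolic class of a $C^1$-generic field is robustly a homoclinic class, unless it consists of saddle connections. Theorem~\ref{C} is incompatible with the robustness in that statement. It does not contradict the assertion that the class of the generic field itself is a homoclinic class.

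As in \cite{CY}, we prove separately the density of the unstable and of the stable manifold of a periodic orbit. The main new step is the connecting lemma of Section~\ref{s.connecting}. It rests on the fact that the flow speed, multiplied by the distance to an invariant set saturated by strong stable leaves, is expanded by the flow. Working at the scale of the flow speed is an idea of Liao, see \cite{GY}.

We leave the following problem open.

\begin{Question}
Let $\dim M=3$ and $r\ge2$. Does Theorem~\ref{A} give robust transitivity for all singular hyperbolic classes, without Lyapunov stability?
\end{Question}

\section{Preliminaries}

\subsection{Chains and singular hyperbolic classes}\label{ss.classes}

For a hyperbolic singularity $\sigma$, let $C^+(\sigma)=\{y:\sigma\dashv y\}$. The continuation of $\sigma$, or of a hyperbolic periodic orbit $\gamma$, is denoted by $\sigma_Y$ or $\gamma_Y$. The relation $\dashv$ is closed. The sets $C(\sigma_Y)$ and $C^+(\sigma_Y)$ are compact, connected, and upper semi-continuous in $Y$.

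A \emph{trapping region} is an open set with smooth boundary along which the field points strictly inward. It is still trapping for nearby fields. Attracting sets and the sets $C^+(\sigma)$ have bases of trapping neighborhoods \cite{Co}.

We call \emph{Lorenz-like class} a singular hyperbolic Lyapunov stable chain-recurrence class which contains a singularity, is not reduced to it, and whose singularities are hyperbolic. The next lemma is standard.

\begin{Lemma}\label{l.structure}
A Lorenz-like class $\Lambda$ of $X$ is singular hyperbolic for $X$, and $X\in E^{cu}$ on $\Lambda$. Each singularity $\sigma\in\Lambda$ is a saddle and satisfies $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$. Moreover $E^s(\sigma)=E^{ss}\oplus E^c$, where $E^c$ is a line with eigenvalue $-\lambda_c$, and the unstable eigenvalues have real parts larger than $\lambda_c$.
\end{Lemma}

\begin{proof}
Assume first that the splitting is for $X$. The vector $X(x)$ is bounded under backward iteration, so it has no component along $E^{ss}$. Along a regular orbit of $W^{ss}(\sigma)$ the direction of $X$ accumulates in $E^{ss}(\sigma)$, so this orbit is not in $\Lambda$. If the splitting were for $-X$, the same argument would contradict the inclusion $W^u(\sigma)\subset\Lambda$ given by Lyapunov stability.

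Since $\Lambda$ is a non-trivial class, it contains regular points of $W^s(\sigma)$ and of $W^u(\sigma)$. Hence $E^c=E^s(\sigma)\cap E^{cu}$ is non-zero. Area expansion gives the remaining assertions.
\end{proof}

We use the following standard consequences of invariant manifold theory \cite{HPS}. There are a compact neighborhood $U_0$ of $\Lambda$ and a $C^1$-neighborhood $\cU_0$ of $X$ such that, for $Y\in\cU_0$:
\begin{itemize}
\item The only singularities in $U_0$ are the continuations of those of $\Lambda$.
\item The maximal invariant set of $U_0$ is singular hyperbolic. Its compact invariant subsets without singularities are hyperbolic, with stable bundle $E^{ss}$.
\item Every point $x$ whose forward orbit stays in $U_0$ has a strong stable leaf $W^{ss}_Y(x)$. The leaves are invariant and uniformly contracted. The local leaves have uniform size and depend continuously on $(x,Y)$ in the $C^1$ topology.
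\end{itemize}
By the shadowing lemma, a non-singular minimal hyperbolic set is a Hausdorff limit of periodic orbits of its own chain-recurrence class.

When the weakest stable eigenvalue of a hyperbolic singularity $\sigma$ is real and simple, the two components of $W^s(\sigma)\setminus W^{ss}(\sigma)$ are called the \emph{sides} of $\sigma$. The strong stable leaves have codimension one in $W^s_{loc}(\sigma)$. Their leaf space is an interval, which the flow contracts to the point $W^{ss}_{loc}(\sigma)$. Thus two points $x,x'$ of the same side satisfy $\varphi_t(x)\in W^{ss}(x')$ for some $t\in\RR$.

\subsection{Genericity}

Let $\gamma$ be a hyperbolic periodic orbit with period $\tau$, and $p\in\gamma$. The phases $\theta^s\colon W^s(\gamma)\to\RR/\tau\ZZ$ and $\theta^u\colon W^u(\gamma)\to\RR/\tau\ZZ$ are defined by
$$x\in W^{ss}(\varphi_{\theta^s(x)}(p)),\qquad x\in W^{uu}(\varphi_{\theta^u(x)}(p)).$$
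For a homoclinic point $x$, the difference $\Delta(x)=\theta^s(x)-\theta^u(x)$ depends only on the orbit of $x$.

\begin{Proposition}\label{p.generic}
For $1\le r\le\infty$ there is a residual set $\cG^r\subset\cX^r(M)$ of fields $X$ with the following properties.
\begin{itemize}
\item[(G1)] Each singularity $\sigma$ is hyperbolic, and the maps $Y\mapsto C(\sigma_Y)$ and $Y\mapsto C^+(\sigma_Y)$ are continuous at $X$ in $\cX^r(M)$.
\item[(G2)] Let $\gamma$ be a hyperbolic periodic orbit. Let $\Xi$ be a side of a singularity or the stable manifold of a hyperbolic periodic orbit. If $W^u(\gamma_Y)$ and $\Xi_Y$ have a transverse intersection for fields $Y$ arbitrarily $C^r$-close to $X$, then so do $W^u(\gamma)$ and $\Xi$.
\item[(G3)] Let $x,x',z$ be transverse homoclinic points of a hyperbolic periodic orbit $\gamma$. If $z$ lies neither on $\gamma$ nor on the orbits of $x,x'$, then $\Delta(z)\ne\Delta(x')-\Delta(x)$.
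\end{itemize}
\end{Proposition}

\begin{proof}
The space $\cX^r(M)$ is a second countable Baire space. Countably many local continuations account for all hyperbolic singularities, hyperbolic periodic orbits and transverse homoclinic orbits, so we may treat one continuation at a time.

Hyperbolicity of the singularities is open and dense, and a semi-continuous map is continuous on a residual set. This gives (G1). The existence of a transverse intersection defines an open set of fields, and (G2) holds outside its boundary. The inequality in (G3) is open. It is dense because multiplying $X$ by $1+s\chi$, with $\chi\ge0$ supported near $z$, changes $\Delta(z)$ and not $\Delta(x)$ or $\Delta(x')$.
\end{proof}

\subsection{Robust estimates at the scale of the flow speed}

Let $\Lambda$ be a Lorenz-like class of $X\in\cX^1(M)$. Extend its splitting continuously to $U_0$ and consider the cones
$$\cC_\beta=\{v^s+v^c: v^s\in E^{ss},\ v^c\in E^{cu},\ |v^s|\le\beta|v^c|\}.$$
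Given $\beta$, a regular point $y\in U_0$ is \emph{aligned} for $Y$ if $Y(y)\in\cC_\beta$. Let $\Sigma_Y$ be the union of compact local stable manifolds, of a fixed small size, of the singularities in $U_0$. We set
$$\psi_Y(y)=|Y(y)|\,d(y,\Sigma_Y).$$
Given $T$, we write $f_Y=\varphi^Y_T$, or simply $f$. We also fix $\Theta\ge1$ such that, for $Y\in\cU_0$ and $|t|\le T+1$, the maps $|Y|$ and $\varphi^Y_t$ are $\Theta$-Lipschitz. In particular $\varphi^Y_t$ changes the speed by a factor at most $\Theta$.

\begin{Lemma}\label{l.estimates}
After reducing $U_0$ and $\cU_0$, there are $T\ge2$, $C\ge1$ and small $\beta,a>0$ such that the following holds for $Y\in\cU_0$.
\begin{enumerate}
\item For $t\ge T-1$, $\varphi_t$ at least halves distances in local strong stable leaves.
\item Points of $U_0$ where $|Y|\ge a/(2\Theta)$ are aligned. If $y$ is aligned and $f(y)\in U_0$, then $f(y)$ is aligned. On the maximal invariant set of $U_0$ one has $Y\in\cC_{\beta/2}$.
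\item One has $\psi_Y\le C|Y|^2$ on $U_0$. If $y$ is aligned and $|Y(y)|<a$, then $\psi_Y(f(y))\ge4\psi_Y(y)$.
\item Let $y$ and $y'=f(y)$ be aligned. Let $x'$ be a point whose forward orbit stays in $U_0$, with $\delta:=d(x',y')\le\beta|Y(y')|$. Then there are $x\in M$ and $t\in[T-1,T+1]$ such that $\varphi_t(x)$ lies in $W^{ss}_Y(x')$, at leaf distance at most $C\delta$ from $x'$, and
$$|Y(y)|\,d(x,y)\le\tfrac18\,|Y(y')|\,\delta.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $C_0$ bound the projections of the splitting. For a singularity $\sigma\in\Lambda$, let $\mu_u$ and $\mu_c$ be the conorms of the maps induced by $D\varphi_T(\sigma)$ on $T_\sigma M/E^s(\sigma)$ and on $E^{cu}(\sigma)$. Fix $T$ so large that item~1 holds and that, on $\Lambda$:
\begin{itemize}
\item $D\varphi_T(\cC_\beta)\subset\cC_{\beta/2}$ for every $\beta$;
\item $D\varphi_{-T}$ multiplies areas in $E^{cu}$ by at most $1/(16C_0)$;
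\item $\mu_u\mu_c\ge5$ at every singularity, which is possible by Lemma~\ref{l.structure}.
\end{itemize}
Below, $o(\cdot)$ is uniform as $\beta,a\to0$ and $U_0,\cU_0$ shrink, with $T$ fixed.

The zeros of $Y$ in $U_0$ are non-degenerate, so $d(y,\Sigma_Y)\le C|Y(y)|$. If $|Y(y)|<a$, then $y$ is close to a singularity. As $\Sigma_Y$ is a locally invariant $C^1$ manifold, $d(f(y),\Sigma_Y)\ge(\mu_u-o(1))\,d(y,\Sigma_Y)$. If $y$ is also aligned, then $|Y(f(y))|=|Df(Y(y))|\ge(\mu_c-o(1))|Y(y)|$. This proves item~3.

For item~4 we use exponential charts at $y$ and $y'$. Write $x'=y'+v^s+v^c$. The leaf of $x'$ is almost parallel to $E^{ss}(y')$. It thus contains a point $x''=y'+v^c+o(\delta)$ at leaf distance at most $2C_0\delta$ from $x'$. Then $f^{-1}(x'')=y+w+o(\delta)$, where $w=Df^{-1}(v^c)$.

Decompose $w=w^\perp+sY(y)$ orthogonally. We have $|s|\le\Theta C_0\delta/|Y(y)|\le\Theta^2C_0\beta$. At distance $O(\delta)$ from $y$, the field equals $Y(y)+O(\delta)$. Hence
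$$x:=\varphi_{-s}(f^{-1}(x''))=y+w^\perp+o(\delta).$$
Since the direction of $Y(y')$ is close to $E^{cu}$,
$$|Y(y)|\,|w^\perp|=|Df^{-1}(Y(y'))\wedge Df^{-1}(v^c)|\le\big(\tfrac1{16}+o(1)\big)|Y(y')|\,\delta.$$
As $|Y(y)|\le\Theta|Y(y')|$, item~4 follows with $t=T+s$.

Once $\beta$ and $a$ are fixed, item~2 follows by continuity after a last reduction of $U_0$ and $\cU_0$.
\end{proof}

The first consequence bounds the speed during a passage near a singularity.

\begin{Corollary}\label{c.passage}
For any $L\ge1$ and $a'>0$ there is $b>0$ with the following property. Let $Y\in\cU_0$, and let $y$ be aligned with $|Y(y)|\ge a'$ and $\psi_Y(y)\ge\eps$. If $y,\dots,f^j(y)\in U_0$ and $|Y(f^i(y))|<a$ for $0\le i<j$, then
$$|Y(f^j(y))|^2\ge\min(L2^j\eps,\,b).$$
\end{Corollary}

\begin{proof}
Item~3 gives $|Y(f^j(y))|^2\ge4^j\eps/C$, which suffices when $2^j\ge CL$. For the finitely many other values of $j$, use $|Y(f^j(y))|\ge a'\Theta^{-j}$.
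\end{proof}

Let $U$ be a trapping region with $\overline U\subset\Int U_0$. A set $W\subset U$ is \emph{saturated} for $Y$ if, whenever $x,x'\in U$ and $\varphi_t^Y(x)\in W^{ss}_Y(x')$ for some $t\ge0$, either both points are in $W$ or neither is.

\begin{Corollary}\label{c.expansion}
There is $\beta'>0$ with the following property. Let $Y$ be $C^1$-close to $X$, let $W\subset U$ be open and saturated, and put $q(y)=|Y(y)|\,d(y,M\setminus W)$. Then every aligned point $y\in U$ satisfies
$$q(f(y))\ge\min\big(8q(y),\ \beta'|Y(f(y))|^2\big).$$
\end{Corollary}

\begin{proof}
Take $\beta'\le\beta$ such that $\beta'\sup|Y|<d(f_Y(\overline U),M\setminus U)$ for all $Y$ near $X$. Let $x'$ be a point of $M\setminus W$ closest to $f(y)$. If $d(x',f(y))>\beta'|Y(f(y))|$, we are done. Otherwise $x'\in U$, and item~4 provides a point $x$, which is outside $W$ by saturation. Hence $8q(y)\le q(f(y))$.
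\end{proof}

\section{Density of the orbits avoiding the singularities}

In this section $\Lambda$ is a Lorenz-like class of an arbitrary $X\in\cX^1(M)$. The theorem below replaces the growth of center-unstable discs in \cite[Section 4]{CY}. As there, the expansion pays for the cost of avoiding the singularities.

\begin{Theorem}\label{t.avoid}
Let $V$ be an open set, $\cV$ a subset of $\cU_0$, and $\eta>0$. For $Y\in\cV$ put $V_Y=\bigcup_{t\ge0}\varphi^Y_t(V)$, and assume that every point $\eta$-close to $V_Y$ has its forward $Y$-orbit in $U_0$. Then there is $m>0$ such that, for every $Y\in\cV$, the points $x$ with
$$\liminf_{t\to+\infty}|Y(\varphi^Y_t(x))|\ge m$$
are dense in $V$.
\end{Theorem}

\begin{proof}
A point of $V$ whose $f$-orbit stays in $\{|Y|<a\}$ belongs to the stable manifold of a saddle. Such points form a meager set. It is therefore enough to approximate a point $y_0\in V_Y$ with $|Y(y_0)|\ge a$.

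Put $B=4\Theta$ and $L=\max(3B/\beta,14BC\Theta)$. Let $\eps_*>0$ be small, independently of $Y$ and $y_0$, and put $m_0=\sqrt{L\eps_*}$. For an arbitrarily small $\eps_0>0$, let $\eps_n=\min(2^n\eps_0,\eps_*)$. We build a pseudo-orbit and then shadow it. The third step checks that all the points used have their forward orbits in $U_0$.

\medskip\noindent\emph{The pseudo-orbit.}
Put $y_{n+1}=f(y_n)$, unless $|Y(y_n)|\ge a>|Y(f(y_n))|$. In that case we jump away from $\Sigma_Y$ in a normal direction, and choose $y_{n+1}$ with
$$d(y_{n+1},f(y_n))\le B\eps_{n+1}/a,\qquad d(y_{n+1},\Sigma_Y)\ge B\eps_{n+1}/(2a).$$
Since $\eps_*$ is small, $|Y(y_{n+1})|\ge|Y(f(y_n))|/2\ge a/(2\Theta)$. Therefore $\psi_Y(y_{n+1})\ge\eps_{n+1}$.

All the $y_n$ are aligned, and every stay in $\{|Y|<a\}$ begins with a jump. Corollary~\ref{c.passage} then gives, for $\eps_*$ small,
\begin{equation}\label{e.speed}
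|Y(y_n)|^2\ge L\eps_n,\qquad |Y(f(y_n))|^2\ge L\eps_{n+1}.
\end{equation}

\noindent\emph{Shadowing.}
Fix $N$ and put $x_N=y_N$. We construct $x_{N-1},\dots,x_0$ such that
\begin{equation}\label{e.shadow}
|Y(y_n)|\,d(x_n,y_n)\le B\eps_n.
\end{equation}
Given $x_{n+1}$, the distance $\delta_n=d(x_{n+1},f(y_n))$ satisfies
$$|Y(f(y_n))|\,\delta_n\le3B\eps_{n+1}\le\beta|Y(f(y_n))|^2.$$
Item~4 of Lemma~\ref{l.estimates} gives a point $x_n$ and a time $t_n\in[T-1,T+1]$. Inequality \eqref{e.shadow} holds because $3B\eps_{n+1}/8\le B\eps_n$.

By \eqref{e.speed}, $\delta_n\le3Bm_0/L$ and $d(x_n,y_n)\le Bm_0/L$. The point $z_n=\varphi_{t_0+\dots+t_{n-1}}(x_0)$ lies in the leaf of $x_n$. Its leaf distance $e_n$ from $x_n$ satisfies $e_0=0$ and $e_{n+1}\le e_n/2+C\delta_n$. Hence
\begin{equation}\label{e.close}
d(z_n,y_n)\le7BCm_0/L\le m_0/(2\Theta),\qquad 0\le n\le N.
\end{equation}

\noindent\emph{The construction can be continued.}
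We have $d(x_0,y_0)\le B\eps_0/a$, so $x_0\in V_Y$ when $\eps_0$ is small. By \eqref{e.close}, the points $y_0,\dots,y_{N+1}$ are then within $m_0/2+B\eps_*/a$ of $V_Y$. The points $x_n$ of the next stage are within $Bm_0/L$ of them. For $\eps_*$ small, all these points are $\eta$-close to $V_Y$. By induction on $N$, both steps are valid for every $N$.

\medskip
When $\eps_n=\eps_*$, inequalities \eqref{e.speed} and \eqref{e.close} give $|Y(z_n)|\ge m_0/2$. The speed is thus at least $m:=m_0/(2\Theta)$ between $z_n$ and $z_{n+1}$. Any limit of the points $x_0$ as $N\to\infty$ has the required property and is within $B\eps_0/a$ of $y_0$.
\end{proof}

\begin{Corollary}\label{c.quasi}
For each singularity $\sigma\in\Lambda$ one has $\Lambda=C^+(\sigma)$. In particular $\Lambda$ has arbitrarily small trapping neighborhoods. Moreover $\Lambda$ contains a periodic orbit.
\end{Corollary}

The last assertion is known \cite{ALM,PYY}.

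\begin{proof}
By Lyapunov stability, Theorem~\ref{t.avoid} applies to $\cV=\{X\}$ and to some neighborhood $V$ of $\Lambda$. The maximal invariant set $K$ of $U_0\cap\{|X|\ge m\}$ is hyperbolic. In any forward invariant open neighborhood $V'\subset V$ of $\Lambda$, a dense set of points $x$ satisfy $\omega(x)\subset K\cap\overline{V'}$. Thus $K\cap\Lambda\neq\emptyset$, and $\Lambda$ contains a periodic orbit by shadowing.

If $V'$ is small, every point of $K\cap\overline{V'}$ is close to a point of $K\cap\Lambda$. The unstable manifold of the orbit of the former meets the stable manifold of the latter. Hence $x\dashv\sigma$ for a dense set of $x\in V'$, and so for all $x\in V'$. This gives $C^+(\sigma)\cap V'=\Lambda$. We conclude since $C^+(\sigma)$ is connected.
\end{proof}

\section{A connecting lemma in the $C^r$ topology}\label{s.connecting}

From here to the end of Section~\ref{s.mixing}, $\Lambda$ is a Lorenz-like class of $X\in\cG^r$. Fix a trapping neighborhood $U$ of $\Lambda$ with $\overline U\subset\Int U_0$, and a periodic orbit $\gamma\subset\Lambda$. Put $H=\overline{W^u(\gamma)}\subset\Lambda$. For $Y$ that is $C^1$-close to $X$, define
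$$W_Y=\{x\in U: W^{ss}_Y(x)\cap W^u(\gamma_Y)\ne\emptyset\}.$$
This set is saturated and contains no singularity. The manifold $W^u(\gamma_Y)$ lies in the maximal invariant set of $U$ and is tangent to $E^{cu}$, so it is transverse to the strong stable leaves. Consequently
\begin{equation}\label{e.open}
\{(x,Y): x\in W_Y\}\text{ is open in }M\times\cX^1(M).
\end{equation}

\begin{Theorem}\label{t.connect}
The set $W_X$ contains every regular point of $H$ lying in the stable manifold of a singularity. It also contains every non-singular minimal subset of $H$.
\end{Theorem}

We deduce it from the following perturbation result. In this section $\varphi_t$, $f$ and $\psi$ refer to $X$.

\begin{Proposition}\label{p.connect}
Let $x\in H$ be regular, and let $K\subset\Lambda$ be a compact invariant set without singularities, possibly empty. There is a smooth vector field $P$, vanishing near $K\cup\Sigma_X$, such that $x\in W_{X+tP}$ for all small $t>0$.
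\end{Proposition}

Given $P$, we write
$$q_t(y)=|X(y)|\,d(y,M\setminus W_{X+tP}).$$
We first create a margin $q_t\ge ct$ at one point, and then carry it along orbits of $X$ that approach $x$. These orbits may cross the support of $P$ many times.

\subsection{Pushing the unstable manifold of a singularity}

A side of a singularity of $\Lambda$ is \emph{reached} if it meets $W^u(\gamma)$. In this case all its points in $U$ belong to $W_X$.

\begin{Lemma}\label{l.push}
Let $\sigma\in\Lambda$ have a reached side, let $p\in W^u_{loc}(\sigma)\setminus\{\sigma\}$ be close to $\sigma$, and put $I=\varphi_{[T/3,2T/3]}(p)$. There are a smooth field $P_0$ and $c>0$ with the following property. Let $\chi\colon M\to[0,1]$ be smooth, equal to $1$ on $I$, and supported close enough to $I$. Then, for $P=\chi P_0$ and all small $t>0$,
$$q_t(f(p))\ge2ct.$$
\end{Lemma}

The admissible range of $t$ depends on $\chi$, but the constant $c$ does not.

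\begin{proof}
Let $\Pi$ be a locally invariant $C^1$ manifold which is tangent to $E^{cu}$ at $\sigma$ and contains $W^u_{loc}(\sigma)$, see \cite{HPS}. The hypersurface $W^u_{loc}(\sigma)$ cuts $\Pi$ into two open halves. Each half meets $W^s_{loc}(\sigma)$ along one orbit, and these two orbits lie in different sides. Let $\Pi^+$ be a half whose orbit lies in a reached side. Fix a compact neighborhood $G_0\subset W_X$ of a point of this orbit.

Take the support of $\chi$ disjoint from the compact set $\Sigma_X\cup\varphi_{(-\infty,0]}(p)$. The backward orbit of a point of $\Pi^+$ close to $p$ stays near this compact set until it enters $G_0$. It is thus also an orbit of $Y=X+tP$ until then. By \eqref{e.open}, $G_0\subset W_Y$ for small $t$. So $W_Y$ contains the intersection of $\Pi^+$ with a neighborhood of $p$ that is independent of $t$.

Since $p$ is close to $\sigma$, we have $T_pM=E^{ss}(p)\oplus T_p\Pi$. Let $\pi$ be the projection on the second factor. Let $\ell$ be a linear form with kernel $E^{ss}(p)\oplus T_pW^u(\sigma)$ which is positive on the vectors pointing into $\Pi^+$. In a chart, the strong stable leaf for $Y$ of a point $p+tv+o(t)$ meets $\Pi$ at $p+t\pi(v)+o(t)$. Therefore, for small $t>0$,
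\begin{equation}\label{e.half}
p+tv+o(t)\in W_Y,\quad\text{uniformly for $v$ in compact subsets of $\{\ell>0\}$.}
\end{equation}

Choose $P_0$ vanishing on $\varphi_{[0,T]}(p)\setminus I$ and such that the vector
$$v_0=-\int_0^TD\varphi_{-s}\big(P_0(\varphi_s(p))\big)\,ds$$
satisfies $\ell(v_0)>0$. Replacing $P_0$ by $\chi P_0$ does not change $v_0$. The variational equation gives, uniformly for bounded $e$,
$$f_Y^{-1}(f(p)+te)=p+t\,(v_0+Df^{-1}(e))+o(t).$$
Fix $c'>0$ such that $\ell(v_0+Df^{-1}(e))>0$ whenever $|e|\le c'$. By \eqref{e.half}, $W_Y$ contains the ball of radius $c't$ around $f(p)$. Take $c=c'|X(f(p))|/2$.
\end{proof}

\begin{Lemma}\label{l.loss}
Let $P$ be a smooth field vanishing near the singularities. For all small $t>0$ and all regular $y\in\Lambda$,
$$q_t(f(y))\ge\min\big(4q_t(y),\ \tfrac12\beta'|X(f(y))|^2\big)-e(y).$$
Here $e(y)=0$ if $\varphi_{[0,T]}(y)$ misses the support of $P$, and $e(y)=C_1t$ otherwise. The constant $C_1$ depends on $P$ only through an upper bound for $\sup|P|$.
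\end{Lemma}

\begin{proof}
For small $t$, all regular points of $\Lambda$ are aligned for $Y=X+tP$. Apply Corollary~\ref{c.expansion} to $Y$ and $W_Y$. If the arc misses the support, this gives the inequality directly.

Otherwise the speeds along the arc are bounded below. The ratios $|Y(y)|/|X(y)|$ and $|Y(f_Y(y))|/|X(f(y))|$ then tend to $1$ uniformly as $t\to0$. Gronwall's inequality, with the Lipschitz constant of $X$, bounds $d(f_Y(y),f(y))$ by a constant times $t\sup|P|$. We conclude since the distance to $M\setminus W_Y$ is $1$-Lipschitz.
\end{proof}

\subsection{Proof of Proposition~\ref{p.connect}}

We may assume $x\notin W_X$, since otherwise $P=0$ works.

\medskip\noindent\emph{Step 1. A compact set $G\subset W_X$.}
Let $\Sigma^+$ be the closure of the part of $\Sigma_X$ contained in reached sides. By Lemma~\ref{l.structure}, $\Lambda\cap\Sigma^+\cap\{|X|\ge a/\Theta\}$ is a compact subset of the reached sides, hence of $W_X$. Let $G\subset W_X$ be a compact neighborhood of this set and of $\gamma$. The points of $\Lambda\setminus G$ where $|X|\ge a/\Theta$ are uniformly far from $\Sigma^+$.

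Suppose that $P$ vanishes near $\Sigma_X$. By (G2), a side that is not reached stays disjoint from $W^u(\gamma_{X+tP})$ for small $t$. The strong stable manifolds of the singularities are also disjoint from it, by the argument of Lemma~\ref{l.structure}. Hence $\Sigma_X\setminus\Sigma^+$ is disjoint from $W_{X+tP}$. This gives $c_0>0$ such that, for small $t$,
\begin{equation}\label{e.entry}
\psi(y)\ge\min(c_0,q_t(y))\quad\text{for all $y\in\Lambda\setminus G$ with $|X(y)|\ge a/\Theta$.}
\end{equation}

\noindent\emph{Step 2. Choice of the orbits.}
Take $x_j\in W^u(\gamma)$ converging to $x$. Let $n_j\ge0$ be the least integer such that $y_j=f^{-n_j}(x_j)\in G$. Since $x\notin W_X$, we have $n_j\to\infty$. We may assume that $y_j\to y\in G\cap\Lambda$.

If $y$ is not in the stable manifold of a singularity, put $p=y$, $k_j=0$, $P=0$ and $c=1$. Since $f(p)\in W_X$, we have $q_t(f(p))\ge2ct$ for small $t$.

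If $y\in W^s(\sigma)$, then $\sigma$ has a reached side, because $y\in W_X$. Take a very small closed ball around $\sigma$ that does not contain $x$. The $f$-orbit of $y$ lies in its interior from some time $i_0$ on. For large $j$, the orbit of $y_j$ makes a long stay in the ball from time $i_0$. Let $k_j<n_j$ be the last time of this stay. Along a subsequence, $f^{k_j}(y_j)$ converges to a point $p\in W^u_{loc}(\sigma)\setminus\{\sigma\}$. Take $c$ and $P=\chi P_0$ from Lemma~\ref{l.push}. The function $\chi$ will be chosen in Step~3.

In both cases we obtain, for each large $j$, an $f$-orbit
$$z_0=f^{k_j+1}(y_j),\ z_1,\ \dots,\ z_n=x_j$$
contained in $\Lambda\setminus G$. As $j\to\infty$, its initial point tends to $f(p)\notin\Sigma_X$.

\medskip\noindent\emph{Step 3. Choice of the constants.}
Let $C_1$ be given by Lemma~\ref{l.loss}. It does not depend on $\chi$. Put $A=c+2C_1$, and choose $n_0\ge1$ and $L\ge1$ with
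$$4^{n_0}c\ge A,\qquad \beta'Lc/2\ge A.$$
Call an index $i$ \emph{perturbed} if $\varphi_{[0,T]}(z_i)$ meets the support of $P$.

In the second case of Step~2, the orbit of $p$ is not periodic and $I$ is disjoint from $K\cup\Sigma_X$. We can therefore take the support of $\chi$ so close to $I$ that:
\begin{itemize}
\item it misses $K\cup\Sigma_X$ and $\varphi_{[0,n_0T]}(f(p))$;
\item two times at which an $X$-orbit visits it differ by less than $T$ or by more than $(n_0+3)T$.
\end{itemize}
For large $j$, the perturbed indices then come in groups of at most two consecutive ones, and each group is preceded by at least $n_0$ unperturbed indices. In the first case no index is perturbed.

Let $b$ be given by Corollary~\ref{c.passage} for $L$ and $a'=\min(a/\Theta,|X(f(p))|/2)$. Fix any $t>0$ small enough for the preceding estimates and such that
$$ct<\min\big(c_0,\psi(f(p))\big),\qquad Lct\le\min\big(b,(a/\Theta)^2\big).$$
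For all large $j$ we have $q_t(z_0)\ge ct$, $\psi(z_0)\ge ct$ and $|X(z_0)|\ge a'$.

\medskip\noindent\emph{Step 4. Propagation.}
We prove by induction that $q_t(z_i)\ge ct$. Assume that this holds up to the index $i$. We first check that
\begin{equation}\label{e.deep}
|X(z_{i+1})|^2\ge Lct.
\end{equation}
This is clear if $|X(z_i)|\ge a$. Otherwise let $z_l$ be the first point of the current stay in $\{|X|<a\}$. Either $l=0$, or $|X(z_l)|\ge a/\Theta$ and \eqref{e.entry} applies to $z_l$. In both situations $\psi(z_l)\ge ct$, and Corollary~\ref{c.passage} gives \eqref{e.deep}.

Lemma~\ref{l.loss} now yields
$$q_t(z_{i+1})\ge\min(4q_t(z_i),At)-e(z_i).$$
An unperturbed index preserves the bound $q_t\ge ct$. After $n_0$ consecutive unperturbed indices we have $q_t\ge At$. The group of perturbed indices that follows lowers this bound by at most $2C_1t$, so $q_t\ge ct$ throughout the group. This completes the induction.

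Thus $q_t(x_j)\ge ct$ for all large $j$. Letting $j\to\infty$ with $t$ fixed gives $q_t(x)>0$, that is, $x\in W_{X+tP}$. \qed

\subsection{Proof of Theorem~\ref{t.connect}}

Let $x\in H$ be a regular point in the stable manifold of a singularity. After iterating, we may assume $x\in\Sigma_X$. By Lemma~\ref{l.structure}, $x$ lies in a side. Proposition~\ref{p.connect} shows that the continuation of this side meets $W^u(\gamma_{X+tP})$ for small $t>0$, and the intersection is transverse. Since $X+tP\to X$ in $\cX^r(M)$, property (G2) implies that the side is reached. Hence $x\in W_X$.

Now let $K\subset H$ be minimal and non-singular. Take $x\in K$ and let $P$ be given by Proposition~\ref{p.connect}. Choose a periodic orbit $\gamma'$ very close to $K$ in the Hausdorff distance. For each $s>0$, the local strong unstable manifold of $\varphi_s(x)$ meets $W^s_{loc}(\gamma')$. Applying $\varphi_{-s}$, we obtain points of $W^s(\gamma')$ that tend to $x$ and whose forward orbits avoid the support of $P$.

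For every small $t>0$, the open set $W_{X+tP}$ contains one of these points. So $W^u(\gamma_{X+tP})$ meets the stable manifold of $\gamma'$ for $X+tP$, transversally. By (G2) this also holds for $X$, and therefore $\gamma'\subset W_X$. Since $W_X$ is open and saturated, it contains $W^u(\gamma')$. As $W^{ss}_{loc}(x)$ meets $W^u(\gamma')$, it contains $x$. \qed

\section{Density of the invariant manifolds}

We now pass from the generic field $X$ to all its $C^1$ perturbations.

\begin{Theorem}\label{t.dense}
The class $\Lambda$ is attracting. If $U$ is small enough and $Y$ is $C^1$-close to $X$, then $W^u(\gamma_Y)$ is dense in the maximal invariant set $\Lambda_Y$ of $\overline U$, and $W^s(\gamma_Y)$ is dense in $U$.
\end{Theorem}

The next lemma adapts the compactness argument of \cite[Section 3]{CY}. Theorem~\ref{t.connect} takes the place of the $C^1$-generic properties used there.

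\begin{Lemma}\label{l.backward}
There is a compact neighborhood $V\subset U$ of $H$ with the following property for $Y$ that is $C^1$-close to $X$. If the backward $Y$-orbit of $x$ stays in $V$, then $x$ belongs to $W_Y$ or to the unstable manifold of a singularity, and in both cases $x\in\overline{W^u(\gamma_Y)}$.
\end{Lemma}

\begin{proof}
We take $V$ so small that its singularities are the continuations of those of $H$. For each singularity $\rho\in H$, fix a small isolating ball $B_\rho$. The compact set $H\cap W^s_{loc}(\rho)\cap\partial B_\rho$ is non-empty, because $W^u(\gamma)$ accumulates on $\rho$. It lies in $W_X$ by Theorem~\ref{t.connect}. Let $G'\subset W_X$ be a compact neighborhood of these sets. By \eqref{e.open}, $G'\subset W_Y$.

For small $V$ and $Y$ close to $X$, there is a fixed open neighborhood $O_\rho$ of $\rho$ with the following property: a backward $Y$-orbit contained in $V$ and starting in $O_\rho$ either converges to $\rho_Y$ or meets $G'$. Indeed, as the initial point tends to $\rho$, $V$ to $H$ and $Y$ to $X$, the first exit points from $B_\rho$ accumulate on $H\cap W^s_{loc}(\rho)\cap\partial B_\rho$.

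The $\alpha$-limit set of a point of $H$ contains a singularity or a non-singular minimal set. By Theorem~\ref{t.connect}, every point of $H$ thus has a backward iterate in $W_X\cup\bigcup O_\rho$. By compactness and \eqref{e.open}, the same holds for the points of $V$, with $Y$ in place of $X$. This proves the first assertion.

Each $\rho\in H$ has a reached side, so $W^u(\gamma_Y)$ meets $W^s(\rho_Y)$ transversally. By the inclination lemma, $W^u(\rho_Y)\subset\overline{W^u(\gamma_Y)}$.

Finally, suppose that $x$ lies in no $W^u(\rho_Y)$. If $\alpha(x)$ contains a singularity, then it meets $G'$. If it does not, then it is contained in $W_Y$ by the first assertion. In both cases there are $t_k\to\infty$ such that $\varphi^Y_{-t_k}(x)$ converges to a point of $W_Y$. The strong stable leaves of these points meet $W^u(\gamma_Y)$ at bounded leaf distance. Applying $\varphi^Y_{t_k}$ gives $x\in\overline{W^u(\gamma_Y)}$.
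\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dense}]
For $Y=X$, the lemma says that every backward orbit contained in $V$ lies in $H$. It follows that $H$ is Lyapunov stable. Otherwise, the first exit points from a small neighborhood, for orbits starting closer and closer to $H$, would accumulate on a point outside $H$ with backward orbit in $V$. As $H$ is also the maximal invariant set of $V$, it is attracting.

The chain-recurrence class $\Lambda$ contains the attracting set $H$, so $\Lambda=H$. We now reduce $U$ so that $\overline U\subset V$. The lemma then gives $\Lambda_Y=\overline{W^u(\gamma_Y)}$.

This argument applies to any periodic orbit $\gamma'\subset\Lambda$, so $\overline{W^u(\gamma')}=\Lambda\supset\gamma$. By Theorem~\ref{t.connect} applied to $\gamma'$, the manifold $W^u(\gamma')$ meets $W^s(\gamma)$. Hence
\begin{equation}\label{e.periodic}
\text{every periodic orbit of $\Lambda$ is contained in $\overline{W^s(\gamma)}$.}
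\end{equation}

The set $W=U\setminus\overline{W^s(\gamma_Y)}$ is open, and it is saturated by continuity of the leaves. Suppose that it is non-empty. Since $U$ is trapping, Theorem~\ref{t.avoid} applies to $U$ and to a $C^1$-neighborhood of $X$. It gives $x\in W$ with $\liminf|Y(\varphi^Y_t(x))|\ge m$. The points $f_Y^n(x)$ are aligned for large $n$, by item~2 of Lemma~\ref{l.estimates}. Corollary~\ref{c.expansion} implies $\liminf q(f_Y^n(x))\ge\beta'm^2$. Thus there is $\eps>0$, independent of $Y$, such that
\begin{equation}\label{e.far}
d\big(\omega(x),W^s(\gamma_Y)\big)\ge\eps.
\end{equation}

For $Y=X$ this contradicts \eqref{e.periodic}, since periodic orbits of $\Lambda$ accumulate on any minimal subset of $\omega(x)$. So $W^s(\gamma)$ is dense in $U$. Some compact part of $W^s(\gamma_Y)$ is then $\eps/2$-dense in $\overline U$ for all $Y$ close to $X$. This excludes \eqref{e.far} for these fields too.
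\end{proof}

\begin{Corollary}\label{c.homoclinic}
For $Y$ that is $C^1$-close to $X$, the transverse homoclinic points of $\gamma_Y$ are dense in the manifold $W^u(\gamma_Y)$. The set $\Lambda_Y$ is the homoclinic class of $\gamma_Y$, and each of its periodic orbits is homoclinically related to $\gamma_Y$.
\end{Corollary}

\begin{proof}
Let $\gamma'\subset\Lambda_Y$ be periodic. The strong stable leaves through an open disc of $W^u(\gamma')$ cover an open set, which meets $W^s(\gamma_Y)$. So the disc itself meets $W^s(\gamma_Y)$, transversally. Taking $\gamma'=\gamma_Y$ gives the first two assertions. For the last one, it remains to note that $\gamma'\subset W_Y$ by Lemma~\ref{l.backward}.
\end{proof}

\section{Topological mixing}\label{s.mixing}

We use the classical link between mixing and the failure of joint integrability of the strong foliations, as \cite{FMT} does for hyperbolic attractors. Corollary~\ref{c.homoclinic} allows us to work near one periodic orbit.

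\begin{Theorem}\label{t.mixing}
For every $Y$ that is $C^1$-close to $X$, the attractor $\Lambda_Y$ is topologically mixing.
\end{Theorem}

\begin{Lemma}\label{l.infinite}
For every $Y$ that is $C^1$-close to $X$, the function $\Delta$ takes infinitely many values on the homoclinic points of $\gamma_Y$.
\end{Lemma}

\begin{proof}
Take $p\in\gamma$ and a homoclinic point $z\in W^{ss}(p)\setminus\gamma$. The strong stable holonomy is a homeomorphism $h$ from a small ball $D$ around $p$ in $W^u(\gamma)$ onto a neighborhood of $z$ in $W^u(\gamma)$. The function $g=\theta^u\circ h-\theta^u$ is continuous on $D$. If $x\in D$ is homoclinic, then so is $h(x)$, with the same phase $\theta^s$. Hence
\begin{equation}\label{e.g}
g(x)=\Delta(x)-\Delta(h(x)).
\end{equation}
Since $\dim D\ge2$, the orbit of $z$ is nowhere dense in $D$ and in $h(D)$. We can thus choose a homoclinic point $x\in D$ such that neither $x$ nor $h(x)$ is on this orbit. By (G3), $g(x)\ne-\Delta(z)=g(p)$.

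The disc $D$, the holonomy and the phases depend continuously on the field in the $C^1$ topology. So $g$ is still non-constant for $Y$. It is continuous on a connected set, hence takes infinitely many values on any dense subset. We conclude by Corollary~\ref{c.homoclinic} and \eqref{e.g}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.mixing}]
All objects now refer to $Y$. Let $\tau$ be the period of $\gamma$, let $p\in\gamma$, and put $E=\overline{W^{uu}(p)}$. The set
$$\Gamma=\{s\in\RR/\tau\ZZ:\varphi_s(E)\subset E\}$$
is a closed subsemigroup of the circle, hence a subgroup.

Every homoclinic orbit has a point $x\in W^{uu}(p)$. The points $\varphi_{k\tau}(x)$ lie in $W^{uu}(p)$ and converge to $\varphi_{\Delta(x)}(p)$. The union of $\gamma$ and the orbit of $x$ is a compact hyperbolic set, on which strong unstable manifolds vary continuously. Thus $W^{uu}(\varphi_{\Delta(x)}(p))\subset E$, that is, $\Delta(x)\in\Gamma$. By Lemma~\ref{l.infinite}, $\Gamma$ is the whole circle. Therefore $E=\overline{W^u(\gamma)}=\Lambda_Y$, for every $p\in\gamma$.

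Let $A,A'$ be non-empty open subsets of $\Lambda_Y$. By compactness, there is $R$ such that the strong unstable disc of radius $R$ around each point of $\gamma$ meets $A'$. The set $A$ contains a homoclinic point $x$ and a small strong unstable disc around it. For all large $t$, the point $\varphi_t(x)$ is close to $\gamma$, and $\varphi_t(A)$ contains its strong unstable disc of radius $R+1$. This disc meets $A'$.
\end{proof}

\section{Classes that are not transitive}

This section is independent of Sections~3 to~6.

\begin{Theorem}\label{t.example}
If $\dim M\ge4$, there are a smooth field $X$, a hyperbolic singularity $\sigma$ and an open $C^1$-neighborhood $\cO$ of $X$ such that:
\begin{enumerate}
\item for $Y\in\cO$, the class $C(\sigma_Y)$ is singular hyperbolic and contains periodic orbits;
\item every smooth $Y\in\cO$ is a $C^\infty$-limit of smooth fields for which this class is not transitive.
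\end{enumerate}
\end{Theorem}

A blender, in the sense of Bonatti and D\'iaz \cite{BD}, keeps part of $W^u(\sigma)$ inside the class. The orbits of the class that pass near $\sigma$ all leave on the same side of $W^u(\sigma)$. We move this manifold until it only touches a small piece of the class.

\subsection{The model}

Let $n=\dim M-3\ge1$. We use coordinates $\xi\in\RR^n$, $u=(u_1,u_2)\in\RR^2$ and $w\in\RR/2\ZZ$. Let $\BB$ be the closed unit ball of $\RR^n$, and put
$$D=[-1,1]^2,\qquad B=\BB\times D,\qquad B'=\BB\times2D.$$
We regard $B$ and $B'$ as subsets of the section $\{w=0\}$.

\paragraph{The singularity.}
On $\RR^2\times[0,1]$, consider the field $Z=2\chi\,u\cdot\partial_u+b\,\partial_w$. Here $\chi\ge0$ and $b$ are smooth functions of $(|u|^2,w)$ such that:
\begin{itemize}
\item $(\chi,b)=(0,1)$ outside a compact subset of $\{|u|<1/4\}\times(0,1)$;
\item $\chi=1$ near $\{b\le0\}$;
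\item on the axis $u=0$, the function $b$ vanishes only at $w=1/3$ and $w=2/3$, and near these two points it equals $1/3-w$ and $w-2/3$.
\end{itemize}
The zeros of $Z$ are a linear saddle with eigenvalues $2,2,-1$ and a source. Off the axis, $|u|$ increases where $\chi>0$, while $|u|$ is constant and $w$ increases where $\chi=0$. So every orbit off the axis reaches $w=1$.

The transition from $w=0$ to $w=1$ has the form $h(u)=\varrho(|u|)\,u/|u|$. We have $\varrho'>0$, $\varrho(s)\ge s$, and $\varrho(s)=s$ for $s\ge1/4$. The limit $\varrho_0=\varrho(0^+)\in(0,1/4)$ is the radius at which the unstable manifold of the saddle exits. By linearity near the saddle, $\varrho'(s)$ is of order $s^{-1/2}$ as $s\to0$. Hence $\|(Dh)^{-1}\|$ is bounded.

Near $B'\times[0,1]$ we set $X=-A\zeta(w)\,\xi\cdot\partial_\xi+Z$. The function $\zeta\ge0$ has compact support in $(0,1)$ and equals $1$ wherever $Z\ne\partial_w$. The constant $A$ is large. Let $\sigma$ be the zero $(0,0,1/3)$.

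\paragraph{The return.}
Define
$$g_\pm(u)=\Big(\frac35u_1\pm\frac3{10},\ \frac15u_2\pm\frac12\Big),\qquad g_0(u)=(\varrho_0,0)+\frac uk,$$
and $Q_i=g_i(D)$. Put $\kappa=1/100$. We take $k$ so large that $Q_0\subset\{|u|<1/4\}$, that $g_0^{-1}\circ h$ expands every vector by at least $2$, and that $D\cap g_0^{-1}(\{|u|=\varrho_0\})$ is a graph over $u_2$ with slope less than $\kappa$. The rectangles $Q_-,Q_0,Q_+$ are disjoint and contained in $\Int D$.

Choose distinct points $\xi_-,\xi_0,\xi_+\in\Int\BB$. For small $\eps>0$ there is an orientation preserving embedding $G\colon B'\to\Int B'$ such that
$$G(\xi,u)=(\xi_i+\eps\xi,\ g_i^{-1}(u))\ \text{ for $u$ near $Q_i$},\qquad G^{-1}(B)=\BB\times\bigcup_iQ_i.$$
To construct it, enlarge slightly the three squares $\{\xi_i\}\times D$. Join them by two bands in $\Int B'\setminus B$, twisted so that the orientations of the squares agree. Parametrize the resulting disc by $2D$, with the prescribed maps near the $Q_i$, and thicken it in the normal directions.

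The embedding $G$ is isotopic to the inclusion. We can thus extend $X$ to $1\le w\le2$ so that the transition from $w=1$ to $w=2$ is $G$. Finally we embed $\RR^{n+2}\times\RR/2\ZZ$ in a ball of $M$ and extend $X$ to $M$ by a cut-off.

\paragraph{The class of $\sigma$.}
The return map $F$ to $\{w=0\}$ sends $B'\setminus\{u=0\}$ into a compact subset of $\Int B'$. It sends $\BB\times(2D\setminus\Int D)$ into $\Int B'\setminus B$. Therefore chains starting at $\sigma$ stay in the region we have built, and cannot come back once they cross the section outside $B$. They cannot reach the second zero either, since it is a source for $Z$. So $C(\sigma)$ meets the section only in $\Int B$, and each of its half-orbits crosses the section or converges to $\sigma$.

Since $G$ is a product near the $Q_i$, the $\xi$-directions and the $(u,w)$-directions define a continuous invariant splitting $E^{ss}\oplus E^{cu}$ over $C(\sigma)$. The Lyapunov exponents along $E^{cu}$ are $-1,2,2$ at $\sigma$. For any other ergodic measure, one is zero and two are positive, because $F$ expands the $u$-directions by at least $5/3$. All these exponents are bounded below independently of $A$, whereas those of $E^{ss}$ tend uniformly to $-\infty$ as $A\to\infty$.

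A continuous subadditive cocycle over a compact set, whose growth rate is negative for every ergodic measure, has a uniformly negative growth rate \cite{Sc}. We apply this to contraction, to domination, and to the backward action on areas in $E^{cu}$. It shows that $C(\sigma)$ is singular hyperbolic for large $A$.

\subsection{Robust properties of the return map}

Let $Y$ be $C^1$-close to $X$, with return map $F$. Let $V\subset B$ be the set of points that converge to $\sigma_Y$ without returning. Let $S$ be the part in $B$ of the first intersection of $W^u(\sigma_Y)$ with the section. The set $\{z\in B\setminus V:F(z)\in B\}$ splits into three parts $R_-,R_0,R_+$, corresponding to the three rectangles. Put $\Omega=F(R_0)\cup S$. A vector $(\dot\xi,\dot u)$ is \emph{horizontal} if $|\dot\xi|\le|\dot u|$.

We choose $\cO$ so that the following properties hold for $Y\in\cO$.
\begin{itemize}
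\item[(P1)] $C(\sigma_Y)$ is singular hyperbolic and meets the section only in $B$. Each of its half-orbits crosses the section or converges to $\sigma_Y$.
\item[(P2)] $V$ is a graph over $\xi\in\BB$ and $S$ is a graph over $u_2\in[-1,1]$, both with slope at most $\kappa$. Moreover $S\subset\{|u_1|\le1/20\}$.
\item[(P3)] $\Omega$ is compact, upper semi-continuous in $Y$, and contained in $\{u_1\ge-1/10\}$.
\item[(P4)] $R_-$, $R_0\cup V$ and $R_+$ are disjoint compact subsets of $\{u\in\Int D\}$. The sets $F(R_-)$, $\Omega$ and $F(R_+)$ lie in fixed disjoint neighborhoods of the three squares, inside $\{|\xi|<1\}$.
\item[(P5)] On each $R_i$, the derivative $DF$ preserves the horizontal vectors and multiplies their component $|\dot u|$ by more than $3/2$.
\item[(P6)] $F$ defines a horseshoe on $R_-\cup R_+$. The points with a given forward itinerary in $\{-,+\}$ form a $C^1$ graph over $\BB$ with slope at most $\kappa$.
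\end{itemize}
Property (P1) follows from the upper semi-continuity of the class, and (P6) from the persistence of affine horseshoes. Away from $V$, the other properties follow by continuity from the model. Points close to $V$ return close to the first intersection of $W^u(\sigma_Y)$ with the section, which gives (P3) and (P4) there.

For (P5) near $V$, consider the plane spanned by $Y$ and a horizontal vector. The orbit spends a bounded time outside a small neighborhood of $\sigma$ and a long time inside it. During this long time the plane becomes close to $E^{cu}$ and its area grows exponentially, uniformly in $Y$. The image of the vector is therefore long and almost parallel to the $u$-plane.

Let $K^+$ be the set of points of $B$ whose iterates stay in $B$ as long as they are defined. It is compact and upper semi-continuous in $Y$. By (P1) it contains $C(\sigma_Y)\cap B$.

\begin{Lemma}\label{l.preimages}
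Every $z\in K^+$ is a limit of points $z'\in K^+$ that have an iterate in $V$. These points can be chosen to persist, with the same itinerary, under small perturbations of $Y$.
\end{Lemma}

\begin{proof}
A \emph{disc of radius $s$ at $z$} is a $C^1$ graph in $B$ through $z$, with horizontal tangent vectors, over the convex set $\{u\in D:|u-u(z)|\le s\}$. Suppose that $z\in R_i$ and that such a disc $\Gamma$ misses $V$. Then $F(\Gamma\cap R_i)$ contains a disc of radius $3s/2$ at $F(z)$. To see this, lift by $u\circ F|_\Gamma$ the segments of $D$ that start at $u(F(z))$ and have length at most $3s/2$. By (P5), the lifts have $u$-length less than $s$. They stay in the compact set $\Gamma\cap R_i$, which does not reach $\partial D$. So they exist, and they define an inverse branch.

Start with an arbitrarily small disc at $z\in K^+$ on which $\xi$ is constant, and repeat this operation. A graph over the whole square $D$ meets $V$. Hence one of the successive discs meets $V$, transversally by (P2). Its preimage gives $z'$. The intersection persists by transversality, and the itinerary persists by (P4).
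\end{proof}

\begin{Lemma}\label{l.blender}
There is $p\in S$ whose forward iterates all belong to $R_-\cup R_+$.
\end{Lemma}

\begin{proof}
Consider the arcs in $B\cap\{|u_1|\le3/5\}$ that are graphs over $u_2\in[-1,1]$ with slope at most $\kappa$. The arc $S$ is one of them. If such an arc has a point with $u_1\ge0$, then it lies in $\{-1/50\le u_1\le3/5\}$. For the model, the image of its intersection with $R_+$ is a graph over $[-1,1]$, with slope at most $\kappa/3$, contained in $\{|u_1|\le8/15\}$. For $\cO$ small, the image under the return map of $Y$ is therefore an arc of the same family. Otherwise the same holds with $R_-$. We obtain a decreasing sequence of compact subarcs of $S$, and take $p$ in their intersection.
\end{proof}

Let $L$ be the graph through $p$ given by (P6), and let $e_1$ be the unit vector in the direction of $u_1$.

\begin{Lemma}\label{l.oneside}
For $0<s\le1/2$, the translate $L-se_1$ is disjoint from $\Omega$.
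\end{Lemma}

\begin{proof}
Suppose that $q\in S$ and $q+se_1\in L$. By the slope bounds on $S$ and $L$, the coordinates of $q-p$ satisfy $|\xi|\le\kappa|u_2|$ and $|u_2|\le\kappa|\xi|$. So they vanish, $q=p$ and $s=0$. Hence $L-se_1$ misses $S$ for $s>0$.

Let $J$ be the set of $s\in(0,1/2]$ such that $L-se_1$ meets $\Omega$. It is closed in $(0,1/2]$. An intersection point lies in $F(R_0)$ and has $u\in\Int D$. Through this point, $F(R_0)$ contains a horizontal surface, which is transverse to $L-se_1$. So $J$ is also open. Since $L\subset\{|u_1|\le1/10\}$, property (P3) gives $1/2\notin J$. Thus $J$ is empty.
\end{proof}

\subsection{Proof of Theorem~\ref{t.example}}

By Lemma~\ref{l.preimages}, $K^+\subset\overline{W^s(\sigma_Y)}$. The horseshoe is transitive, is contained in $K^+$, and attracts the point $p\in W^u(\sigma_Y)$. It is therefore contained in $C(\sigma_Y)$. With (P1), this proves item~1.

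Let $Y\in\cO$ be smooth. Take a smooth isotopy $T_s$ of the section, supported near the middle component of $G(B')\cap B$, and equal to the translation by $se_1$ on a smaller neighborhood containing $\Omega$. By modifying $Y$ in a flow box ending at the section, we obtain a smooth family $Y_s$ with $Y_0=Y$ and return map $F_s=T_s\circ F$. The sets $R_\pm$, the restrictions of $F$ to them, and $L$ do not depend on $s$. We add an index $s$ to the other sets.

Fix an arbitrarily small $s_1>0$. By Lemma~\ref{l.oneside}, $\Omega_{s_1}\cap L=\emptyset$. Let $L_j$ be the compact set of points whose first $j$ symbols agree with those of $p$. These sets decrease to $L$, so we can fix $j$ with $\Omega_{s_1}\cap L_j=\emptyset$. The set
$$\{s\in[0,s_1]:\ \Omega_s\cap K^+_s\cap L_j\ne\emptyset\}$$
is closed, contains $0$, and does not contain $s_1$. Let $s<s_1$ be its maximum. We claim that
\begin{equation}\label{e.touch}
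F_s(R_{0,s})\cap K^+_s\cap L_j=\emptyset.
\end{equation}
Otherwise some point of $K^+_s$ has an itinerary starting with $0$ and continuing with the first $j$ symbols of $p$. By Lemma~\ref{l.preimages}, such a point also exists for slightly larger parameters. This contradicts the maximality of $s$.

Hence there is a point $z\in S_s\cap K^+_s\cap L_j$. It lies in $W^u(\sigma_{Y_s})\cap\overline{W^s(\sigma_{Y_s})}$, and so in $C(\sigma_{Y_s})$. Let $z'$ be a point of the class, in the section and close to $z$. By (P1) and (P4), it belongs to $K^+_s$, to $L_j$ and to $\Omega_s$. By \eqref{e.touch}, it belongs to $S_s$.

A forward orbit that is dense in a compact invariant set has this set as its $\omega$-limit set. If the class were transitive, some orbit would thus cross $S_s$ infinitely many times. By the definition of $S_s$, each orbit crosses it at most once. So $C(\sigma_{Y_s})$ is not transitive. \qed

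\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
A singular hyperbolic class without singularities is a hyperbolic basic set. If it is Lyapunov stable, it is an attractor, and it is robustly transitive by structural stability. A Lyapunov stable hyperbolic singularity is a sink. It remains to treat the Lorenz-like classes.

The fields with hyperbolic singularities form an open and dense subset of $\cX^r(M)$. We work in a small open part of it, where the finitely many singularities have continuations. For each singularity $\sigma$, let ${\cal L}_\sigma$ be the set of fields $Y$ such that $C(\sigma_Y)$ is Lorenz-like. Let ${\cal A}_\sigma\subset{\cal L}_\sigma$ be the set where this class satisfies the conclusion of Theorem~\ref{B}, and hence that of Theorem~\ref{A}. The set ${\cal A}_\sigma$ is open.

Theorem~\ref{t.dense}, Corollary~\ref{c.homoclinic} and Theorem~\ref{t.mixing} give
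$$\cG^r\cap{\cal L}_\sigma\subset{\cal A}_\sigma.$$
Here we use that the stable manifolds of homoclinically related orbits have the same closure. It suffices to show that ${\cal L}_\sigma\setminus{\cal A}_\sigma$ is nowhere dense.

Suppose that it is dense in a non-empty open set $\cV$. By upper semi-continuity of the class and robustness of singular hyperbolicity, we can reduce $\cV$ so that $C(\sigma_Y)$ is singular hyperbolic and $\sigma_Y$ is a saddle for all $Y\in\cV$. Take $X\in\cV\cap\cG^r$ and fields $Y_k\in{\cal L}_\sigma\setminus{\cal A}_\sigma$ converging to $X$.

Corollary~\ref{c.quasi}, which needs no genericity, gives $C(\sigma_{Y_k})=C^+(\sigma_{Y_k})$. By (G1), $C(\sigma_X)=C^+(\sigma_X)$. This class is therefore Lyapunov stable and contains $W^u(\sigma_X)\ne\{\sigma_X\}$. So $X\in\cG^r\cap{\cal L}_\sigma\subset{\cal A}_\sigma$. Since ${\cal A}_\sigma$ is open, this contradicts the choice of the $Y_k$.
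\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Take $\cO$ from Theorem~\ref{t.example}. Smooth fields are dense in $\cX^r(M)$, so the fields whose class is not transitive are $C^r$-dense in $\cO\cap\cX^r(M)$.

Suppose that $C(\sigma_Y)$ is robustly transitive for some $Y\in\cO$, with compact neighborhood $N$. For $Z$ close to $Y$, the maximal invariant set of $N$ is transitive, and it contains $C(\sigma_Z)$ by upper semi-continuity. It is thus equal to $C(\sigma_Z)$. This class is then transitive for all $Z$ near $Y$, a contradiction.
\end{proof}

\end{document}
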